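\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Zero-cycles and weak approximation on cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth cubic surface with a rational point over a number field. We show that, away from the prime $2$, weak approximation for rational points on $X$ is governed by zero-cycles. Precisely, finitely many local points lying on tangent lines can be approximated by a rational point if and only if a global zero-cycle of degree $1$ has the same local Brauer invariants of order $3$. There is no hypothesis on the Galois action on the lines or on the reduction of $X$. The criterion holds automatically unless a decomposition group at a bad place meets one particular conjugacy class of $W(E_6)$. In general it reduces the Colliot-Th\'el\`ene--Sansuc conjecture for such points to the conjecture for zero-cycles. The main step is an approximation theorem for effective zero-cycles of any degree at least $3$, which needs no restriction at $2$.
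\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field and $X/k$ a smooth cubic surface. By global reciprocity, the closure of $X(k)$ in the adelic points lies in the Brauer--Manin set $X(\mathbb{A}_k)^{\Br}$. Colliot-Th\'el\`ene and Sansuc \cite{CS80,CS81} conjectured that reciprocity is the only constraint, both for points and for zero-cycles. We use the following forms of their conjectures.

\begin{conjecture}\label{conj:points}
The set $X(k)$ is dense in $X(\mathbb{A}_k)^{\Br}$.
\end{conjecture}

\begin{conjecture}\label{conj:cycles}
Let $(z_v)_v$ be a family of local zero-cycles of degree $1$ orthogonal to $\Br(X)$. For every $n\geq 1$ and every finite set of places $S$, there is a zero-cycle $z$ of degree $1$ on $X$ with $z=z_v$ in $\CH_0(X_{k_v})/n$ for all $v\in S$.
\end{conjecture}

The second statement is the more flexible, since one may extend the base field and take norms. It is also closer to what Selmer group methods produce. Morgan \cite{Mor} studies the parity of $2$-Selmer ranks of hyperelliptic Jacobians in quadratic extensions. Control of such parities, together with finiteness of Shafarevich--Tate groups, forces points on torsors under Jacobians. In special situations these yield rational points on surfaces \cite{MS}, but in general they yield only zero-cycles \cite{CSS}. This raises the question considered here: how much of Conjecture \ref{conj:points} can be recovered from information about zero-cycles?

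\subsection{Known cases of the conjectures}
Conjecture \ref{conj:cycles} holds for conic bundles over $\PP^1$ by work of Salberger \cite{Sal}; see also \cite{HW}. Conjecture \ref{conj:points} holds when $X$ contains a rational line, by Salberger--Skorobogatov \cite{SS}. For a general $X$ with a rational point, Swinnerton-Dyer \cite{SD01} uses chords and tangents to obtain approximation at places where the reduction is sufficiently mild. Browning--Zanoli \cite{BZ} prove the Hasse principle for almost all cubic surfaces over $\mathbb{Q}$. Smooth cubic hypersurfaces in at least $17$ variables satisfy weak approximation by a theorem of Skinner \cite{Ski}.

Liang \cite{Lia} shows that Conjecture \ref{conj:points}, over all finite extensions of $k$, implies Conjecture \ref{conj:cycles}. In the other direction, Alexeev--Schreieder \cite{AS}, completing work of Coray \cite{Cor} and Voisin \cite{Voi}, prove that a cubic surface with a zero-cycle of degree $1$ has a rational point. Thus Conjecture \ref{conj:cycles} implies the existence part of Conjecture \ref{conj:points}. We treat the approximation part.

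\subsection{Main result}

\begin{defi}
Let $F$ be a local field and $X/F$ a smooth cubic hypersurface. A point $y\in X(F)$ is \emph{tangential} if there are a point $x\in X(F)$ and an $F$-line $\ell\not\subset X$ with $\ell\cdot X=2x+y$. We allow $y=x$. Denote by $X(F)^+$ the closure of the set of tangential points.
\end{defi}

On a plane cubic, $y$ would be $-2x$. So passing from $X(F)$ to $X(F)^+$ is a way of discarding the prime $2$. The set $X(F)^+$ is large, and can be all of $X(F)$ even when the reduction is very bad; see Lemma \ref{lem:size}.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth cubic surface over a number field $k$, with $X(k)\neq\emptyset$. Let $S$ be a finite set of places and let $y=(y_v)\in\prod_{v\in S}X(k_v)^+$. The following are equivalent:
\begin{itemize}
\item[(i)] $y$ lies in the closure of $X(k)$,
\item[(ii)] there is a zero-cycle $z$ of degree $1$ on $X$ such that $\beta(z)=\beta(y_v)$ for all $v\in S$ and all $\beta\in\Br(X_{k_v})[3]$.
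\end{itemize}
\end{theorem}

The Galois group acts on $\Pic(X_{\bar k})$ through $W(E_6)$. An element of $W(E_6)$ has \emph{type $3A_2$} if it has order $3$ and fixes no non-zero vector of the root lattice. Call a finite place \emph{exceptional} if $X$ has bad reduction there and the image of its decomposition group contains an element of type $3A_2$.

\begin{cor}\label{cor:uncond}
Suppose that $X(k)\neq\emptyset$ and that $S$ contains no exceptional place. Then the closure of $X(k)$ contains $\prod_{v\in S}X(k_v)^+$.
\end{cor}

\begin{cor}\label{cor:cond}
Assume Conjecture \ref{conj:cycles} with $n=3$ for smooth cubic surfaces over $k$ having a rational point. Let $S$ be a finite set of places.
\begin{itemize}
\item[(i)] Let $X$ be such a surface and let $(y_v)\in X(\mathbb{A}_k)^{\Br}$ satisfy $y_v\in X(k_v)^+$ for $v\in S$. Then $(y_v)_{v\in S}$ lies in the closure of $X(k)$.
\item[(ii)] Let $V/k$ be a smooth cubic hypersurface of dimension at least $3$ with $V(k)\neq\emptyset$. Then the closure of $V(k)$ contains $\prod_{v\in S}V(k_v)^+$.
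\end{itemize}
\end{cor}

\begin{remark}
These results fall short of Conjecture \ref{conj:points} in two ways. We do not prove Conjecture \ref{conj:cycles}, which is needed at exceptional places. Nor do we treat points outside $X(k_v)^+$, such as those on the spherical component of a disconnected real locus. For the latter we obtain only Corollary \ref{cor:cubic} below.
\end{remark}

\subsection{Reduction to a question about effective cycles}
Write $X^{(d)}$ for the $d$-th symmetric power of $X$, whose points are the effective zero-cycles of degree $d$. Theorem \ref{thm:main} is deduced from the case $d=3$ of our second result. It converts an equality in finitely many local Chow groups into topological approximation.

\begin{theorem}\label{thm:cycles}
Let $X/k$ be a smooth cubic surface with $X(k)\neq\emptyset$, let $S$ be a finite set of places, and let $d\geq 3$. For $v\in S$ let $Z_v\in X^{(d)}(k_v)$. Suppose that there is a zero-cycle $z$ on $X$ with $z=Z_v$ in $\CH_0(X_{k_v})$ for all $v\in S$. Then $(Z_v)$ lies in the closure of $X^{(d)}(k)$.
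\end{theorem}

\begin{cor}\label{cor:cubic}
Let $u,u'\in X(k)$ and $(x_v)\in X(\mathbb{A}_k)^{\Br}$. If $S$ contains no exceptional place, then $(x_v+u+u')_{v\in S}$ lies in the closure of $X^{(3)}(k)$.
\end{cor}

\subsection{Comparison with work of Coray and Colliot-Th\'el\`ene}
Lowering the degree of an effective cycle by Riemann--Roch, on a curve of small genus through it, is Coray's method \cite{Cor}. Colliot-Th\'el\`ene \cite{CT20} developed it for surfaces with a rational point, where the degree can be brought down to $3$. Approximating local divisors within a global linear system is standard in the fibration method, going back to \cite{Sal}. We use both ideas, as well as the classical chord through two conjugate points \cite{Man}.

These descents keep track of the class of a cycle but not of its position. Three further ingredients are needed for that. Proposition \ref{prop:cancel} globalises an arbitrary local rational equivalence, with no general position assumption. Lemma \ref{lem:remove} deletes a point from a cycle while barely moving the others. Proposition \ref{prop:genus2} passes from degree $3$ to degree $1$ by doubling in the Jacobian of a curve of genus $2$. This last step is where the prime $2$ is lost.

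\subsection{Overview of the paper}
Section \ref{sec:local} collects the local facts we need. Section \ref{sec:families} contains two continuity lemmas. In Section \ref{sec:cancel} we prove Theorem \ref{thm:cycles} up to adding auxiliary points, and in Section \ref{sec:lower} we remove those points. Section \ref{sec:genus2} constructs rational points from cycles of degree $3$. The remaining results are proved in Section \ref{sec:proofs}.

\subsection*{Notation and conventions}
All fields have characteristic $0$, apart from residue fields. We write $H$ for the hyperplane class of $X$, $h\in\CH_0(X)$ for the class of a line section, and $A_0(X)\subset\CH_0(X)$ for the degree $0$ part. A subscheme of $X$ of length $2$ spans a line. If that line is not contained in $X$, its third intersection with $X$ is the \emph{residual point}. This defines a morphism from an open subset of $\Hilb^2X$ to $X$.

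From Section \ref{sec:families} onwards $k$ is a number field, $X/k$ is a smooth cubic surface with a rational point, and $S\neq\emptyset$. Put $k_S=\prod_{v\in S}k_v$. An object over $k_S$ is a tuple of objects over the $k_v$, and conditions on it are imposed at each $v\in S$.

An \emph{$S$-cycle} of degree $d$ is an element of $X^{(d)}(k_S)$. It is \emph{approximable} if it lies in the closure of $X^{(d)}(k)$. A sum of approximable $S$-cycles is approximable. Effective cycles converge precisely when their geometric points can be ordered so as to converge. If the limit is reduced, this is the same as convergence in the Hilbert scheme.

\section{Local preliminaries}\label{sec:local}

In this section $X$ is a smooth cubic surface over a local field $F$, with $X(F)\neq\emptyset$.

\subsection{The Chow group}
We use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{itemize}
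\item[(i)] \textup{(Koll\'ar \cite{Kol99}.)} The $R$-equivalence classes in $X(F)$ are open. In particular, $X(F)\to\CH_0(X)$ is locally constant.
\item[(ii)] \textup{(Swinnerton-Dyer \cite{SD93}.)} The group $\Br(X)/\Br(F)=H^1(F,\Pic X_{\bar F})$ is killed by $2$ or by $3$.
\item[(iii)] \textup{(Colliot-Th\'el\`ene \cite{CT83}.)} If $F$ is nonarchimedean, an element of $A_0(X)$ orthogonal to $\Br(X)$ is zero. If moreover $X$ has good reduction, then $A_0(X)=0$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:two}
We have $6A_0(X)=0$. If $a\in A_0(X)$ is orthogonal to $\Br(X)[3]$, then $2a=0$.
\end{lemma}

\begin{proof}
For archimedean $F$ we have $2A_0(X)=0$, by taking norms from $\mathbb{C}$. Otherwise, evaluation at a rational point splits $\Br(F)\to\Br(X)$. By Theorem \ref{thm:known}(ii), both $6A_0(X)$ and $2a$ are then orthogonal to $\Br(X)$. Now apply part (iii).
\end{proof}

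\begin{lemma}\label{lem:weyl}
If the Galois image in $W(E_6)$ contains no element of type $3A_2$, then $\Br(X)[3]=\Br(F)[3]$.
\end{lemma}

\begin{proof}
Let $P$ be a Sylow $3$-subgroup of the image. It suffices to show that $H^1(P,\Pic X_{\bar F})=0$. An element of order $9$ has characteristic polynomial $t^6+t^3+1$ on the root lattice, so its cube has type $3A_2$. Hence every non-trivial element of $P$ has order $3$, and has trace $3$ or $0$. Averaging traces shows that $P$ fixes a non-zero vector. Thus $P$ lies in a parabolic subgroup of type $D_5$, $A_5$, $A_4+A_1$ or $2A_2+A_1$. In each case a Sylow $3$-subgroup is conjugate to a subgroup of $W(A_5)=S_6$. This group permutes a basis of $\Pic X_{\bar F}$, which gives the vanishing.
\end{proof}

\subsection{Tangential points}
The next lemma illustrates the scope of Theorem \ref{thm:main}, and is not used in its proof. For nonarchimedean $F$, let $\mathbb{F}_q$ be the residue field and $\varpi$ a uniformiser.

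\begin{lemma}\label{lem:size}\leavevmode
\begin{itemize}
\item[(i)] We have $X(\mathbb{C})^+=X(\mathbb{C})$, and $X(\mathbb{R})^+$ contains the non-orientable component of $X(\mathbb{R})$.
\item[(ii)] If $X$ has good reduction and $q\geq 41$ is odd, then $X(F)^+$ contains every point whose reduction lies on none of the $27$ lines.
\item[(iii)] Let $q$ be prime to $6$, and let $X$ be given by $f(x_0,x_1,x_2)+\varpi x_3^3=0$, where $f$ reduces to a smooth plane cubic $E$. If $E(\mathbb{F}_q)$ has odd order and contains no flex, then $X(F)^+=X(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ lie on no line, and move it to $(0:0:0:1)$. Then $X$ has equation $x_3^2f_1+x_3f_2+f_3=0$, with $f_i$ a ternary form of degree $i$. The quartic $\Gamma:f_2^2=4f_1f_3$ is smooth, and a point of $\Gamma(F)$ with $f_1\neq 0$ shows that $y$ is tangential. At most two points of $\Gamma$ have $f_1=0$. This proves the complex case, and (ii) follows from the Weil bound and Hensel's lemma. If $F=\mathbb{R}$ and $\Gamma(\mathbb{R})=\emptyset$, the real locus of the blow-up at $y$ is a covering space of $\PP^2(\mathbb{R})$. That is impossible when $y$ lies on the non-orientable component, whose blow-up has Euler characteristic at most $0$.

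In (iii), the first three coordinates of any $y\in X(F)$ reduce to a point $P'\in E(\mathbb{F}_q)$. By hypothesis, $P'$ is the residual point of the tangent at some $P\in E(\mathbb{F}_q)$ with $P\neq P'$. The polar conic of $P'$ meets $E$ transversally at $P$. By Hensel's lemma, the polar quadric of $y$ contains a point $x\in X(F)$ lying over $P$. The line $xy$ is tangent to $X$ at $x$, and is not contained in $X$.
\end{proof}

\section{Approximation in families of curves}\label{sec:families}

\begin{notation}
Denote by $U$ the interior of the closure of $X(k)$ in $X(k_S)$.
\end{notation}

There is a dominant rational map $\PP^2\dashrightarrow X$ over $k$ by \cite{Kol02}. It is generically \'etale, so weak approximation on $\PP^2$ shows that $U\neq\emptyset$. In particular, $X(k)$ is Zariski dense.

\begin{lemma}\label{lem:transport}
Let $\mathcal{C}\to B$ be a smooth projective family of geometrically connected curves over a $k$-variety. Let $b_j\in B(k)$ converge to $b\in B(k_S)$. Let $Q_j,P_j$ be effective divisors on $\mathcal{C}_{b_j}$, defined over $k$, converging to divisors $Q,P$ on $\mathcal{C}_b$. Suppose that $Y\in|Q-P|$ is defined over $k_S$, and that $H^1(\mathcal{C}_b,\OO(Y))=0$. Then for large $j$ there are divisors $Y_j\in|Q_j-P_j|$, defined over $k$, with $Y_j\to Y$.
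\end{lemma}

\begin{proof}
Replace $B$ by the fibre product of two relative symmetric powers of $\mathcal{C}$. We then have a line bundle on $\mathcal{C}$ with fibres $\OO(Q_j-P_j)$ and $\OO(Q-P)$. Over the open subset of $B$ where $H^1$ of the fibres vanishes, its direct image is a vector bundle whose formation commutes with base change. The section defining $Y$ is therefore a limit of sections over $k_S$ on the curves $\mathcal{C}_{b_j}$. By weak approximation in each vector space $H^0(\mathcal{C}_{b_j},\OO(Q_j-P_j))$, these sections may be taken over $k$. Let $Y_j$ be their divisors.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $X'$ be the blow-up of $X$ at a finite, possibly empty, set of rational points. Let $\mathcal{L}$ be a line bundle on $X'$, and let $C\in|\mathcal{L}|$ be a smooth geometrically connected curve over $k_S$. Let $\xi$ be an effective divisor on $C$ with $H^1(C,\mathcal{L}|_C(-\xi))=0$. If $k$-subschemes $\xi_j\subset X'$ converge to $\xi$ in the Hilbert scheme, then for large $j$ there are curves $C_j\in|\mathcal{L}|$, defined over $k$, with $\xi_j\subset C_j$ and $C_j\to C$.
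\end{lemma}

\begin{proof}
Since $H^1(X',\OO)=0$, both maps
\[H^0(X',\mathcal{L})\otimes k_S\longrightarrow H^0(C,\mathcal{L}|_C)\longrightarrow H^0(\xi,\mathcal{L}|_\xi)\]
are surjective. So on a neighbourhood of $\xi$ in the Hilbert scheme, the sections of $\mathcal{L}$ vanishing on the subscheme form a vector bundle. Conclude by weak approximation in its fibres.
\end{proof}

\begin{remark}\label{rem:deform}
The same proof shows that every subscheme near $\xi$ lies on a member of $|\mathcal{L}|$ near $C$. This holds for the analytic topology over $k_S$, and for the Zariski topology over an algebraically closed field.
\end{remark}

\section{Globalising rational equivalences}\label{sec:cancel}

\subsection{Complete intersections}

\begin{lemma}\label{lem:ci}
Let $Z$ be an $S$-cycle which is rationally equivalent, at each $v\in S$, to a zero-cycle $z$ on $X$. Then there is an $S$-cycle $P$ such that $P$ and $Z+P$ are both approximable.
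\end{lemma}

\begin{proof}
Differences of approximable $S$-cycles form a group, which contains $z$. So it is enough to show that this group contains the tuple equal to $\operatorname{div}(f)$ at one place $v$ and to $0$ elsewhere. Here $f$ is a non-zero rational function on an integral curve $C\subset X_{k_v}$.

Write $f=s_1/s_2$ with $s_1,s_2$ forms of the same degree. Choose a form $s$ with divisor $C+C'$, where $C$ is not a component of $C'$. Choose a form $g$ vanishing on $C'$ but not on $C$. Choose also $g'$ vanishing on $C$ but on no component of $C'$, with $\deg g'=\deg gs_1$; this is possible if $\deg g$ is large. Put $\sigma_i=gs_i+g'$. Then $\sigma_1/\sigma_2$ restricts to $f$ on $C$, and to $1$ on each component of $C'$. Hence
\[\operatorname{div}(f)=[s=\sigma_1=0]-[s=\sigma_2=0].\]
At the other places of $S$, take forms of the same degrees with $\sigma_1=\sigma_2$ and with $s=\sigma_1=0$ finite. The cycle of a finite complete intersection depends continuously on its equations. By weak approximation for the coefficients, both resulting $S$-cycles are approximable.
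\end{proof}

\subsection{Cancellation}
We now want to subtract $P$. It may be non-reduced, so global cycles close to $P$ and $Z+P$ need not lie on a convergent family of smooth curves in $X$. We use instead hyperelliptic curves mapping to $X$, on which colliding points can be separated.

\begin{proposition}\label{prop:cancel}
Let $Z$ be as in Lemma \ref{lem:ci}. There are $u_1,\dots,u_m\in U$, with $m\geq 1$, such that $Z+u_1+\dots+u_m$ is approximable. They may be taken distinct and disjoint from $Z$.
\end{proposition}

\begin{proof}
Take $P$ as in Lemma \ref{lem:ci} and put $Q=Z+P$. Choose effective cycles $Q_j\to Q$ and $P_j\to P$ over $k$.

\emph{Step 1: a double plane.} Choose $o\in X(k)$ lying on no line of $X$, and on no tangent plane at a geometric point of any $Q_v$. Projection from $o$ is a double cover $\pi:\operatorname{Bl}_oX\to\PP^2$, branched along a smooth quartic and unramified on the support of $Q$. Its covering involution $\iota$ is defined over $k$. Let $U'\subset U$ be the non-empty open set of points avoiding the ramification curve and the tangent section at $o$. Then $\iota(U')\subset U$, and $\pi(U')$ is open. Choose a line at infinity over $k$ that misses the image of $Q$ and some point of $\pi(U')$. In the corresponding affine coordinates the cover is
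\[w^2=\Delta(x_1,x_2),\qquad \deg\Delta=4.\]

\emph{Step 2: interpolation.} Write $Q_j$ and $P_j$ as push-forwards of finite \'etale $k$-schemes $T_j'$ and $T_j''$, repeating closed points according to multiplicity. Put $T_j=T_j'\sqcup T_j''$, let $n$ be its degree, and let $f_j:T_j\to X$ be the given map. Each $k_v$ has finitely many \'etale algebras of degree at most $n$. Passing to a subsequence, we may therefore identify the base changes of $T_j'$ and $T_j''$ to $k_S$ with fixed schemes $T'$ and $T''$. Put $T=T'\sqcup T''$. As $X(T)$ is compact, we may also assume that $f_j$ converges to some $f\in X(T)$. Then $f_*T'=Q$ and $f_*T''=P$.

Choose an embedding $\tau$ of the support of $Q$ in $\mathbb{A}^1_{k_S}$, and a generator $\rho$ of the $k_S$-algebra $\OO(T)$. For small $\eta\in k_S^\times$, the function $t_\eta=\tau\circ f+\eta\rho$ generates $\OO(T)$. Let $\mu_\eta(t)$ be its characteristic polynomial. Let $\phi_\eta\in k_S[t]^2$ be the pair of polynomials of degree less than $n$ with $\phi_\eta(t_\eta)=\pi\circ f$.

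Over $\bar k_v$, group the geometric points of $T$ according to their image $p$ under $f$. This gives a factorisation $\mu_\eta=\prod_p\mu_{\eta,p}$, and $\phi_\eta$ is determined by
\[\phi_\eta\equiv\pi(p)\pmod{\mu_{\eta,p}}\quad\text{for all }p.\]
As $\eta\to 0$, the polynomial $\mu_{\eta,p}$ tends to a power of $t-\tau(p)$. These limits are pairwise coprime. By the Chinese remainder theorem, $\phi_\eta$ converges to some $\phi$. Write $\mu$ for the limit of $\mu_\eta$.

For fixed $\eta$, weak approximation gives generators of the algebras $\OO(T_j)$ converging to $t_\eta$. A diagonal argument now yields, along a subsequence, generators $t_j\in\OO(T_j)$ with characteristic polynomials $\mu_j$, and pairs $\phi_j\in k[t]^2$ of degree less than $n$, such that
\[\phi_j(t_j)=\pi\circ f_j,\qquad t_j\to\tau\circ f,\qquad\mu_j\to\mu,\qquad\phi_j\to\phi.\]

\emph{Step 3: the curves.} Fix $a\in k$ with $\mu(a)\in k_S^\times$. For a pair $\theta$ of polynomials of degree at most $1$, put $\psi=\phi+\mu\theta$. We claim that $\Delta(\psi(t))$ is separable of degree $4(n+1)$ for general $\theta$. It does not vanish at the roots of $\mu$, by the choice of $o$. Away from those roots the map $(t,\theta)\mapsto\psi(t)$ is smooth, so separability follows from generic smoothness. The degree is as stated when the leading coefficient of $\theta$ is general. By weak approximation we can choose such a $\theta$ over $k$, with moreover $\psi(a)\in\pi(U')$.

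Put $\psi_j=\phi_j+\mu_j\theta$, so that $\psi_j\to\psi$. The smooth projective curves
\[C_j:w^2=\Delta(\psi_j(t)),\qquad C:w^2=\Delta(\psi(t))\]
are, for large $j$, fibres of one smooth family mapping to $X$. The pair $(t_j,w\circ f_j)$ embeds $T_j$ in $C_j$. This gives divisors $\widetilde Q_j$ and $\widetilde P_j$ lying over $Q_j$ and $P_j$. Their limits $\widetilde Q$ and $\widetilde P$ are the images of $Q$ and $P$ under $p\mapsto(\tau(p),w(p))$. Thus $\widetilde Z=\widetilde Q-\widetilde P$ is effective and pushes forward to $Z$.

\emph{Step 4: conclusion.} Choose $a_1,\dots,a_r\in k$ close to $a$ in $k_S$, such that the points $\psi(a_i)$ are distinct, lie in $\pi(U')$, and avoid the image of $Z$. Let $F_j$ and $F$ be the sums of the fibres of $C_j$ and $C$ over the $a_i$. The push-forward of $F$ is a sum of $2r$ distinct points of $U$, disjoint from $Z$. For $r$ large we have $H^1(C,\OO(\widetilde Z+F))=0$. Apply Lemma \ref{lem:transport} to $\widetilde Q_j+F_j$ and $\widetilde P_j$, with $Y=\widetilde Z+F$, and push forward to $X$.
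\end{proof}

\section{Lowering the degree}\label{sec:lower}

\subsection{Removing points of $U$}

\begin{lemma}\label{lem:remove}
Let $X'$, $\mathcal{L}$ and $C$ be as in Lemma \ref{lem:curves}. Let $Y$ be an $S$-cycle, let $u_1,\dots,u_m\in U$, and put $W=\sum u_i$. Suppose that $Y+W$ is reduced, avoids the blown-up points and lies on $C$, and that
\begin{equation}\label{eq:vanishing}
H^1(C,\OO(Y))=0\quad\text{and}\quad H^1(C,\mathcal{L}|_C(-Y-2W))=0.
\end{equation}
If $Y+W$ is approximable, then so is $Y$.
\end{lemma}

\begin{proof}
Let $Q_j\to Y+W$ be cycles over $k$. For large $j$ they split over $k_S$ as $Y_j+\sum_iu_{ij}$, with $Y_j\to Y$ and $u_{ij}\to u_i$.

Let $u_i'\in C(k_S)$ be close to $u_i$ but different from it at each place. Then $u_i'\in U$, so $u_i'$ is a limit of rational points. As $u_i'\to u_i$, the subscheme $\{u_i,u_i'\}$ tends to the divisor $2u_i$ on $C$. Passing to a subsequence, we obtain $b_{ij}\in X(k)$, different from $u_{ij}$, such that $\{u_{ij},b_{ij}\}$ tends to $2u_i$ in $\Hilb^2X'$.

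The $k$-subschemes $Q_j\cup\{b_{1j},\dots,b_{mj}\}$ then converge to $Y+2W\subset C$. By Lemma \ref{lem:curves} they lie on curves $C_j\to C$ defined over $k$. Now apply Lemma \ref{lem:transport} to $Q_j$ and $P_j=\sum_ib_{ij}$.
\end{proof}

Call an $S$-cycle of degree $N$ \emph{generic} if, at each $v$, the coordinates of its geometric points generate a field of transcendence degree $2N$ over $k$. By Baire's theorem, any $S$-cycle becomes generic after moving its closed points arbitrarily little, each over its own residue field. Repeated points are moved independently.

\begin{lemma}\label{lem:peel}
Let $Y+u$ be a generic $S$-cycle of degree $N\geq4$, with $u\in U$. If $Y+u$ is approximable, then so is $Y$.
\end{lemma}

\begin{proof}
For $r\in\{0,1,2\}$, blow up $r$ general rational points of $X$. This gives a del Pezzo surface $X'$ with exceptional curves $E_i$. For $n\geq2$ consider
\[\mathcal{L}=nH-2\sum_iE_i=-2K_{X'}+(n-2)H.\]
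It is ample and globally generated, so a general $C\in|\mathcal{L}|$ is smooth and geometrically connected. Put $d_n=3n(n+1)/2$. Adjunction and Riemann--Roch give
\[g(C)=d_{n-1}+1-r,\qquad h^0(C,\mathcal{L}|_C)=d_n-3r,\qquad h^1(C,\mathcal{L}|_C)=0.\]
We can choose $n$ and $r$ so that
\begin{equation}\label{eq:range}
g(C)+1\leq N\leq h^0(C,\mathcal{L}|_C)-1.
\end{equation}
Indeed, $r=0$ covers $d_{n-1}+2\leq N\leq d_n-1$ for each $n\geq 2$. For $n\geq3$, the choice $r=2$ covers $N=d_{n-1}$ and $N=d_{n-1}+1$. Finally, $(n,r)=(2,1)$ covers $N=4$.

Work over $\bar k$, and let $p_1,\dots,p_N$ be general points of a smooth $C\in|\mathcal{L}|$. The first inequality in \eqref{eq:range} makes $p_1+\dots+p_{N-1}$ non-special. The second implies that $p_1+\dots+p_{N-1}+2p_N$ imposes independent conditions on $\mathcal{L}|_C$; for the double point we use that the characteristic is $0$. So the open set of tuples $(C,p_1,\dots,p_N)$ satisfying \eqref{eq:vanishing}, with $W=p_N$, is non-empty. By Remark \ref{rem:deform} it dominates $(X')^N$.

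Since $Y+u$ is generic, there is for each $v$ a smooth curve in $|\mathcal{L}|$ over $\bar k_v$ which contains it and satisfies \eqref{eq:vanishing}. Such curves form an open subset of a projective space over $k_v$, so one of them is defined over $k_v$. Apply Lemma \ref{lem:remove}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cycles}}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
By Theorem \ref{thm:known}(i), moving the closed points of $Z$ slightly does not change its class. We may therefore assume that $Z$ is generic. Let $W=u_1+\dots+u_m$ be as in Proposition \ref{prop:cancel}. We first exchange $W$ for points in generic position.

Choose $n$ with $3n>d+2m$, and so large that there is a smooth $C\in|nH|$ over $k_S$ containing $Z+W$. Let $g$ be its genus. Take points $y_1,\dots,y_g\in C(k_S)$ close to $u_1$, hence in $U$, and put $Y=Z+\sum y_i$. Since $K_C=(n-1)H$, the second group in \eqref{eq:vanishing} is dual to $H^0(C,\OO(Y+2W-H))$. The degree of this line bundle is $d+g+2m-3n\leq g-1$. As $C^g\to\Pic^g_C$ is dominant, a general choice of the $y_i$ makes both groups in \eqref{eq:vanishing} vanish, and makes $Y+W$ reduced.

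Now move the $y_i$ slightly within $U$, keeping $Z$ and $W$ fixed, so that $Y$ becomes generic. By Remark \ref{rem:deform} we can move $C$ along with them, and \eqref{eq:vanishing} persists by semicontinuity. The cycle $Y+W=(Z+W)+\sum y_i$ is approximable. By Lemma \ref{lem:remove}, so is $Y$. Finally, since $d\geq3$, Lemma \ref{lem:peel} removes $y_g,\dots,y_1$ in turn.
\end{proof}

\section{From cubic points to rational points}\label{sec:genus2}

\begin{proposition}\label{prop:genus2}
Let $x\in X(k_S)$, and suppose that there is a zero-cycle $z$ on $X$ with $z=x_v$ in $\CH_0(X_{k_v})$ for all $v\in S$. Let $\ell\not\subset X$ be a line over $k_S$ with $\ell\cdot X=2x+y$. Then $y$ lies in the closure of $X(k)$.
\end{proposition}

\begin{proof}
Blow up two general rational points to obtain a del Pezzo surface $X'$ of degree $1$, with canonical class $K$. A smooth $D\in|-2K|$ has genus $2$, and $K_D=-K|_D$. So for a divisor $\xi$ on $D$, the hypothesis of Lemma \ref{lem:curves} reads
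\begin{equation}\label{eq:g2}
H^0(D,\OO(\xi-K_D))=0.
\end{equation}
This holds for $\xi=2p$ whenever $p$ is not a Weierstrass point. By Remark \ref{rem:deform}, a general tangent direction on $X'$ is therefore tangent to a smooth $D\in|-2K|$ at a non-Weierstrass point. Such curves $D$ form an open subset of a pencil.

By Theorem \ref{thm:known}(i) and continuity of the residual point, we may perturb $(x,\ell)$. So we may assume that $x$ lies off the exceptional curves, and that there is a smooth $D\in|-2K|$ over $k_S$ tangent to $\ell$ at the non-Weierstrass point $x$.

Write $p\mapsto\bar p$ for the hyperelliptic involution of $D$. Choose $p\in D(k_S)$ such that $x,p,\bar p$ are distinct and off the exceptional curves. For $p'\in D(k_S)$ close to $p$, but different from it at each place, put
\[A=x+p'+\bar p.\]
The class of $p+\bar p\sim K_D$ in $\CH_0(X'_{k_v})$ is $2K^2$, which comes from $\CH_0(X')$. Moreover, $p'$ and $p$ have the same class by Theorem \ref{thm:known}(i). Hence Theorem \ref{thm:cycles} provides cycles $A_j\to A$ over $k$.

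No two points of $A$ are hyperelliptic conjugates. Every member of $|K_D+q|$, for $q$ a point, contains such a pair. So $\xi=A$ satisfies \eqref{eq:g2}, and the $A_j$ lie on curves $D_j\to D$ defined over $k$.

The Abel--Jacobi map $D^{(2)}\to\Pic^2_D$ is an isomorphism away from $K_D$, and
\[2A-2K_D\sim 2x+2(p'-p).\]
For $p'$ close to $p$ this class therefore contains a unique effective divisor $Y$. It is non-special, and $Y\to2x$ as $p'\to p$. Fix $D^*\in|-2K|$ over $k$, different from $D$ at each place. Apply Lemma \ref{lem:transport} with $Q_j=2A_j$ and $P_j=D_j\cap D^*$. We find that $Y$ is a limit of $k$-subschemes of $X$ of length $2$. Their residual points are rational, so the residual point of $Y$ lies in the closure of $X(k)$. As $p'\to p$, that point tends to $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proofs}

Proposition \ref{prop:genus2} requires the whole class of $x$ to be global, whereas we have information only at $3$. Passing to a quadratic extension removes the discrepancy.

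\begin{proof}[Proof of Theorem \ref{thm:main}]
Evaluation of a Brauer class is locally constant, and $\Br(X_{k_v})[3]$ is finite. So if (i) holds, any rational point close enough to $y$ serves as $z$.

Now assume (ii). By Lemma \ref{lem:two} we have $2z=2y_v$ in $\CH_0(X_{k_v})$. Using Theorem \ref{thm:known}(i), we may perturb $y$ and assume that $\ell_v\cdot X=2x_v+y_v$, where $x_v\in X(k_v)$ lies on no line and its tangent section has an ordinary node.

Choose a quadratic extension $L=k(\sqrt{\delta})$ such that, for every place $w$ above $v\in S$, the two tangents at this node are defined over $L_w$. Either tangent meets $X$ in $3x_v$. So in $\CH_0(X_{L_w})$ we have $3x_v=h$ and $y_v=h-2x_v=x_v$. It follows that
\[h-2z=h-2y_v=x_v\quad\text{in }\CH_0(X_{L_w}).\]

Let $u\in X(L\otimes k_S)$ be close to $x$. Each $u_w$ then has class $h-2z$, lies on no line, and has a nodal tangent section with tangents defined over $L_w$. Apply Proposition \ref{prop:genus2} over $L$ to one of these tangents. Its residual point is $u$ itself. Thus the closure of $X(L)$ contains a neighbourhood of $x$.

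Let $\gamma$ be a $k_S$-analytic arc in $X$ with $\gamma(0)=x$ and non-zero velocity along $\ell$. For small $\epsilon\in k_S^\times$, the point $\gamma(\epsilon\sqrt\delta)$ is a limit of points of $X(L)$. Pairing these points with their conjugates shows that the subscheme $\{\gamma(\epsilon\sqrt\delta),\gamma(-\epsilon\sqrt\delta)\}$ is a limit of $k$-subschemes. Its residual point therefore lies in the closure of $X(k)$, and tends to $y$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uncond}]
At a place which is not exceptional, each class in $\Br(X_{k_v})[3]$ is constant on $X(k_v)$. This is clear at archimedean places. At the others it follows from Theorem \ref{thm:known}(iii) or Lemma \ref{lem:weyl}. So condition (ii) of Theorem \ref{thm:main} holds with $z$ any rational point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cond}]
Part (i) is immediate from Theorem \ref{thm:main}.

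For (ii), the set $V(k)$ is Zariski dense by \cite{Kol02}. Take a general $x_0\in V(k)$, and let $G$ be the Grassmannian of $3$-planes through $x_0$. Then $x_0$ is a base point of a Lefschetz pencil on some smooth threefold linear section of $V$. The vanishing cycles of this pencil are conjugate up to sign, and span a space of dimension $6$. They therefore generate an irreducible root subsystem of $E_6$ of rank $6$, which must be $E_6$. So the surface sections parametrised by $G$ have geometric monodromy group $W(E_6)$.

It suffices to approximate the residual points $y_v$ of general tangent lines $\ell_v$ of $V$. The pairs consisting of a tangent line missing $x_0$ and a member of $G$ containing it form an irreducible variety. By Bertini's theorem, the section of $V$ is smooth for a general pair. Hence $\ell_v$ lies in some $\Pi_v\in G(k_v)$ with smooth section.

By Hilbert's irreducibility theorem with approximation \cite{Eke}, there is $\Pi\in G(k)$, arbitrarily close to each $\Pi_v$, such that $X=V\cap\Pi$ is smooth with Galois image $W(E_6)$. Then $\Br(X)=\Br(k)$ by \cite{SD93}. By the implicit function theorem, $X(k_v)$ has a tangential point close to $y_v$. Now apply part (i), using $x_0$ at the places outside $S$.
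\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
A Sylow $2$-subgroup of the Galois image fixes one of the $27$ lines. So $X$ becomes a conic bundle over $\PP^1$ after an extension $L/k$ of odd degree $e$. By the projection formula, $(x_v)$ remains orthogonal to the Brauer group over $L$. Conjecture \ref{conj:cycles} is known for $X_L$ \cite{Sal,HW}. It gives a cycle $z_L$ of degree $1$ with $z_L=x_v$ in $\CH_0(X_{L_w})/2$ for all $w\mid v\in S$.

Put $z'=N_{L/k}z_L-(e-1)u$, so that $z'-x_v\in2A_0(X_{k_v})$ for $v\in S$. Since $v$ is not exceptional, $2A_0(X_{k_v})=0$ by Theorem \ref{thm:known}(iii) and Lemmas \ref{lem:two} and \ref{lem:weyl}. Now apply Theorem \ref{thm:cycles} with $z=z'+u+u'$.
\end{proof}

\begin{thebibliography}{CSS26}

\bibitem[AS26]{AS} V. Alexeev and S. Schreieder, \emph{Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces}, arXiv:2609.15930.

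\bibitem[BZ26]{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CT83]{CT83} J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983).

\bibitem[CT20]{CT20} J.-L. Colliot-Th\'el\`ene, \emph{Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray)}, Enseign. Math. \textbf{66} (2020).

\bibitem[CS80]{CS80} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980.

\bibitem[CS81]{CS81} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch}, Duke Math. J. \textbf{48} (1981).

\bibitem[CSS26]{CSS} J.-L. Colliot-Th\'el\`ene, F. Scavia and A. Skorobogatov, \emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves}, arXiv:2607.18906.

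\bibitem[Cor76]{Cor} D. Coray, \emph{Algebraic points on cubic hypersurfaces}, Acta Arith. \textbf{30} (1976).

\bibitem[Eke90]{Eke} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990.

\bibitem[HW16]{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. \textbf{183} (2016).

\bibitem[Kol99]{Kol99} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. \textbf{150} (1999).

\bibitem[Kol02]{Kol02} J. Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002).

\bibitem[Lia13]{Lia} Y. Liang, \emph{Arithmetic of $0$-cycles on varieties defined over number fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem[Man86]{Man} Yu. I. Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

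\bibitem[Mor23]{Mor} A. Morgan, \emph{$2$-Selmer parity for hyperelliptic curves in quadratic extensions}, Proc. Lond. Math. Soc. \textbf{127} (2023).

\bibitem[MS24]{MS} A. Morgan and A. Skorobogatov, \emph{Hasse principle for intersections of two quadrics via Kummer surfaces}, preprint, 2024.

\bibitem[Sal88]{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988).

\bibitem[SS91]{SS} P. Salberger and A. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. \textbf{63} (1991).

\bibitem[Ski97]{Ski} C. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997).

\bibitem[SD93]{SD93} P. Swinnerton-Dyer, \emph{The Brauer group of cubic surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{113} (1993).

\bibitem[SD01]{SD01} P. Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces}, Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001.

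\bibitem[Voi25]{Voi} C. Voisin, \emph{Rank $2$ vector bundles and degrees of points of del Pezzo surfaces}, preprint, 2025.

\end{thebibliography}

\end{document}
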